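\documentclass[12pt]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{S^{n-1}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title{On the smooth logarithmic Minkowski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification}: 52A40, 35J96.\\
\emph{Key Words}: Cone-volume measure, logarithmic Minkowski problem, $L_p$ Minkowski problem, Monge-Amp\`ere equation, regularity.}

\begin{document}

\begin{abstract}
Every smooth positive function on $\Sp$, $n\geq3$, is shown to be the density of the cone-volume measure of a convex body that is either smooth with the origin in its interior, or smooth apart from a single facet whose centroid is the origin. The facet cannot be avoided: for an open set of densities, no solution has the origin in its interior. It also follows that the $L_p$ Minkowski problem with a positive continuous density has a solution with $C^1$ boundary for all $-n<p<1$.
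\end{abstract}

\maketitle

\section{Introduction}

We work in $\R^n$, $n\geq2$, with origin $o$, and write $\sigma$ for the $(n-1)$-dimensional Hausdorff measure on the unit sphere $\Sp$. Let $K$ be a \emph{convex body}, that is, a compact convex set with interior points, and let $h_K$ be its support function. The \emph{surface area measure} $S_K$ assigns to a Borel set $\omega\subset\Sp$ the area of the set of boundary points of $K$ that have an outer normal in $\omega$.

The classical Minkowski problem has a complete answer (see Schneider \cite{SCH}). A finite measure on $\Sp$ is a surface area measure exactly when its barycenter is $o$ and no great subsphere carries it. Moreover, by the work of Lewy, Nirenberg, Pogorelov, Cheng and Yau, and Caffarelli, a smooth positive density gives a smooth body.

When $o\in K$, the \emph{cone-volume measure} of $K$ is given by $dV_K=\frac1n h_K\,dS_K$.

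\medskip
\textbf{Logarithmic Minkowski problem:} Which finite Borel measures on $\Sp$ are cone-volume measures of convex bodies with the origin in the interior? In particular, does every smooth positive density come from a smooth body of this kind?
\medskip

This is the case $p=0$ of the $L_p$ Minkowski problem of Lutwak \cite{LUT}, which prescribes $dS_{K,p}=h_K^{1-p}dS_K$. For a measure with density $f$ one has to solve
\begin{equation}\label{eq}
S_{K,p}=f\sigma ,
\end{equation}
the weak form of the equation $h^{1-p}\det(\nabla^2h+hI)=f$. We refer to \cite{BOR} for a survey, to \cite{BAH,LW} for recent work on necessary conditions, and to \cite{OAI,LSX} for the recent proofs of the symmetric and the centered logarithmic Brunn-Minkowski inequalities, which are not used here.

A non-zero finite measure $\mu$ satisfies the \emph{subspace concentration condition} if
\begin{equation}\label{scc}
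\mu(L\cap\Sp)\leq\frac{\dim L}{n}\,\mu(\Sp)
\end{equation}
for all linear subspaces $L$ with $0<\dim L<n$, and equality occurs only if $\mu$ is concentrated on the union of $L$ and a complementary subspace. If equality never occurs, then $\mu$ satisfies the \emph{strict subspace concentration inequality}. B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} proved that an even measure is the cone-volume measure of an origin-symmetric body exactly when it satisfies the subspace concentration condition.

Without symmetry there are two basic results. The first one \cite{BHZ} extends a theorem of Zhu \cite{ZHU}. In it, $L$ is called essential if it is the positive hull of $L\cap\supp\mu$. The second one is from \cite{CLZ}.

\begin{theorem}[B\"or\"oczky, Heged\H{u}s, Zhu]\label{thBHZ}
Let $\mu$ be a discrete measure whose support lies in no closed hemisphere. If the subspace concentration condition holds for the essential subspaces, then $\mu=V_P$ for a polytope $P$ with $o\in\Int P$.
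\end{theorem}

\begin{theorem}[Chen, Li, Zhu]\label{thCLZ}
If $\mu$ satisfies the subspace concentration condition, then $\mu=V_K$ for a convex body $K$ with $o\in K$.
\end{theorem}

In Theorem~\ref{thCLZ} the origin may lie on $\partial K$. In that case $V_K$ does not see the faces that contain $o$, and the equation is singular at their normals. For this reason the theorem does not settle the smooth problem.

The same difficulty occurs for other $p$. Call a Borel function \emph{pinched} if it lies between two positive constants. For pinched $f$ and $-n<p<1$, equation \eqref{eq} has a solution with $o\in K$, and $o\in\Int K$ if $p\leq2-n$ (Chou and Wang \cite{CW}, see also \cite{BBCY}). For $p=0$ the last statement covers only the plane. Bianchi, B\"or\"oczky and Colesanti \cite{BBC} proved that solutions are $C^1$ if $n\leq3$, or $p<4-n$, or $S_K(\{h_K=0\})=0$. For $2-n<p<1$ they also constructed a body with $o$ inside a facet for which $f$ is positive and continuous. For a related degeneration of anisotropic Gauss curvature flows, see \cite{AND} and the introduction of \cite{AGN}. Since solutions are not unique, one singular solution does not exclude a smooth one with the same $f$.

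Our goal is to determine how regular a solution can always be found. For $n\geq3$, put
$$
p_n=-\frac{n^2-n-8+4\sqrt{2(n-1)(n-2)}}{n+7}.
$$
We will see that $2-n<p_n<\min\{0,4-n\}$. Hence the following theorem includes the logarithmic problem in every dimension $n\geq3$.

\begin{theorem}\label{main}
Let $n\geq3$ and $p_n<p<1$, and let $f$ be pinched. Then \eqref{eq} has a solution $K$ with $C^1$ boundary that is of one of the following two types.
\begin{enumerate}
\item[(A)] The origin is an interior point of $K$, and $\partial K$ contains no segment.
\item[(B)] The origin is the centroid of a facet $F$ of $K$, and $\partial K\setminus F$ contains no segment.
\end{enumerate}
If $f\in C^{k,\alpha}$, where $k\geq0$ and $0<\alpha<1$, then $\partial K$ in case {\rm(A)}, and $\partial K\setminus F$ in case {\rm(B)}, is a $C^{k+2,\alpha}$ hypersurface with positive Gauss curvature.
\end{theorem}

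The exponents left out here are covered by \cite{BBC}, which gives the following.

\begin{corollary}\label{corC1}
For all $n\geq2$, $-n<p<1$ and pinched $f$, equation \eqref{eq} has a solution with $C^1$ boundary.
\end{corollary}

Type (B) cannot be removed from Theorem~\ref{main}, even for analytic data.

\begin{theorem}\label{nonex}
Let $n\geq3$, $0\leq p<1$ and $e\in\Sp$. There is a $\lambda_0=\lambda_0(n,p)>0$ such that if $\lambda\geq\lambda_0$ and
$$
\tfrac12\exp(\lambda\, u\cdot e)\leq f(u)\leq2\exp(\lambda\, u\cdot e)\qquad\text{for all }u\in\Sp,
$$
then every solution of \eqref{eq} satisfies $S_K(\{h_K=0\})>0$. In particular, no solution is strictly convex, and none has the origin in its interior.
\end{theorem}

So the second question in the logarithmic Minkowski problem has a negative answer for all $n\geq3$, and the obstruction amounts to exactly one facet. In addition, the strict subspace concentration inequality is not sufficient if the origin has to be interior. It remains sufficient for measures that are, roughly speaking, at most one-dimensional.

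\begin{theorem}\label{general}
Let $\mu$ satisfy the strict subspace concentration inequality.
\begin{enumerate}
\item[(i)] There is a convex body $K$ with $o\in K$ and $V_K=\mu$ such that the restriction of $S_K$ to $\{h_K=0\}$ is zero or a single atom.
\item[(ii)] If $\supp\mu$ lies in no closed hemisphere, and $\int|u-v|^{-1}d\mu(u)=\infty$ for all $v\in\supp\mu$, then $\mu=V_K$ for a convex body $K$ with $o\in\Int K$.
\end{enumerate}
\end{theorem}

The integral in (ii) diverges for discrete measures, and also for arc length on a finite union of smooth arcs.

Our solutions are the minimizers of the min-max functional used in \cite{CW,ZHU,BHZ}, which for $p=0$ and constant $f$ is the entropy studied by Guan and Ni \cite{GN}. The main task is to exclude a minimizer that has the origin on its boundary but not inside a facet. Cutting off a cap does this for $p>4-n$. The remaining exponents, including $p=0$ for $n=3,4$, need the second variation. In Section~\ref{secnec} we prove the inequality behind Theorem~\ref{nonex}, and show that the two types of minimizers are uniformly separated. We do not obtain a criterion that decides the type for every $f$, and we do not know whether $p_n$ is optimal.

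\section{Preliminaries}

Here we fix notation and list the known results that we need. Facts without a reference can be found in \cite{SCH}.

We write $V$ for volume, $B^n$ for the unit ball, $\kappa_n=V(B^n)$, and $|M|$ for the $(n-1)$-dimensional measure of a set $M$. The orthogonal projection of $M$ to $e^\perp$ is $M|_{e^\perp}$. Integrals without a domain are over $\Sp$. The letters $c,C$ denote positive constants that may change from line to line.

The face of $K$ with outer normal $u$ is $F(K,u)$, and a \emph{facet} is a face of dimension $n-1$. If $o\in K$, then $N(K,o)=\{u\in\R^n:h_K(u)=0\}$ is the normal cone at $o$. Minkowski's inequality states that
\begin{equation}\label{mink}
\frac1n\int h_K\,dS_Q\geq V(Q)^{\frac{n-1}n}V(K)^{\frac1n},
\end{equation}
with equality only for homothetic bodies. If the centroid of $K$ is $o$, then $E\subset K\subset nE$ for an origin-symmetric ellipsoid $E$ (see \cite{KLS}), and the Blaschke-Santal\'o inequality holds:
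\begin{equation}\label{BS}
\int h_K^{-n}\,d\sigma\leq\frac{n\kappa_n^2}{V(K)}.
\end{equation}

Let $\Omega\subset\Sp$ be a closed set that lies in no closed hemisphere. We write $\mathcal K(\Omega)$ for the family of convex bodies that are intersections of half-spaces with outer normals in $\Omega$. Equivalently, $\supp S_K\subset\Omega$. Since $S_K$ is weakly continuous in $K$, this family is closed in the space of convex bodies. If $o\in K\in\mathcal K(\Omega)$, then $N(K,o)$ is the positive hull of $\{u\in\Omega:h_K(u)=0\}$, which is $\{o\}$ if this set is empty.

For a probability measure $m$ and a function $k\geq0$, let
$$
\|k\|_{q,m}=\Big(\int k^q\,dm\Big)^{1/q}\quad(q\neq0),\qquad \|k\|_{0,m}=\exp\int\log k\,dm .
$$
These means increase with $q$. For $p<1$ and $p'=p/(p-1)$, the reverse H\"older inequality (Jensen's inequality if $p=0$) reads
\begin{equation}\label{holder}
\|k\|_{p,m}\,\|w\|_{p',m}\leq\int kw\,dm .
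\end{equation}

Suppose $o\in K$ and $e\in\Sp$, and let $H(y)=h_K(e+y)$ for $y\in e^\perp$. The Monge-Amp\`ere measure $M_H(\omega)=|\partial H(\omega)|$ corresponds to $(u\cdot e)\,dS_K(u)$ under the map $u=(e+y)/|e+y|$. Hence, wherever $S_{K,p}$ has density $f$,
\begin{equation}\label{chart}
H^{1-p}\,dM_H=(1+|y|^2)^{-\frac{n+p}2}f(u)\,dy .
\end{equation}

Parts (i) and (ii) of the next statement are contained in Theorems 1.1 and 1.2 of \cite{BBC}, and rest on \cite{CA1}. Part (iii) follows from \cite{CA2} and Schauder theory applied to \eqref{chart}, because $H$ is strictly convex when $\partial K$ is $C^1$.

\begin{theorem}[Caffarelli; Bianchi, B\"or\"oczky, Colesanti]\label{reg}
Let $p<1$, let $f$ be pinched, and let $K$ solve \eqref{eq}.
\begin{enumerate}
\item[(i)] If $o\in\Int K$, then $\partial K$ is $C^1$ and contains no segment. If $o\in\partial K$ has a unique outer unit normal $u_0$, then $\partial K$ is $C^1$, and $\partial K\setminus F(K,u_0)$ contains no segment.
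\item[(ii)] If $n\leq3$ or $p<4-n$, then $\partial K$ is $C^1$.
\item[(iii)] If $\partial K$ is $C^1$ and $f\in C^{k,\alpha}$, then the part of $\partial K$ with normals in $\{h_K>0\}$ is $C^{k+2,\alpha}$ and has positive Gauss curvature.
\end{enumerate}
\end{theorem}

\section{An extremal problem and its Euler-Lagrange equation}\label{secext}

Let $p<1$, let $\mu$ be a probability measure on $\Sp$ that is not concentrated on a great subsphere, and let $\Omega\supset\supp\mu$ be as above. Unless stated otherwise, $\Omega=\Sp$. Define
$$
\Phi_\mu(K,\xi)=\|h_{K-\xi}\|_{p,\mu}\quad(\xi\in K),\qquad\Phi_\mu(K)=\sup_{\xi\in K}\Phi_\mu(K,\xi).
$$
The functional $\Phi_\mu(K)$ is positive, translation invariant and homogeneous of degree one. We consider the problem
\begin{equation}\label{ext}
\inf\{\Phi_\mu(Q):Q\in\mathcal K(\Omega)\text{ and }V(Q)=1\}.
\end{equation}
For $p=0$ and finite $\Omega=\supp\mu$, this is the problem of \cite{ZHU,BHZ}, where the best $\xi$ is always interior. Here it may lie on the boundary.

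\begin{lemma}\label{cont}
The supremum defining $\Phi_\mu(K)$ is attained. If $K_j$ tends to a convex body $K$ and $\mu_j\to\mu$ weakly, then $\Phi_{\mu_j}(K_j)\to\Phi_\mu(K)$, and every limit of maximizing points for $(K_j,\mu_j)$ is a maximizing point for $(K,\mu)$.
\end{lemma}

\begin{proof}
Let $\xi_j\in K_j$ tend to $\xi$. For $\delta>0$ and large $j$, we have $h_{K_j-\xi_j}\leq h_{K-\xi}+\delta$. Letting $j\to\infty$ and then $\delta\to0$ gives
$$
\limsup_{j\to\infty}\Phi_{\mu_j}(K_j,\xi_j)\leq\Phi_\mu(K,\xi).
$$
In particular, $\Phi_\mu(K,\cdot)$ is upper semicontinuous, and it attains its supremum.

If $x\in\Int K$ and $\xi\in K$, then $h_{K-(1-t)\xi-tx}\geq(1-t)h_{K-\xi}$ for $0<t<1$. So the supremum may be taken over $\Int K$. For $x\in\Int K$ we have $\Phi_{\mu_j}(K_j,x)\to\Phi_\mu(K,x)$. Therefore $\liminf\Phi_{\mu_j}(K_j)\geq\Phi_\mu(K)$, and the lemma follows.
\end{proof}

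We call $K$ \emph{extremal} if it solves \eqref{ext} and is translated so that $o\in K$ and $\Phi_\mu(K)=\Phi_\mu(K,o)$. For such a body we use the notation
$$
h=h_K,\qquad dm=\frac{h^p\,d\mu}{\int h^p\,d\mu},\qquad b=\int\frac{u}{h}\,dm,\qquad J=\int\frac{uu^T}{h}\,dm ,
$$
with $m=\mu$ if $p=0$. By the next lemma, $b$ and $J$ are well defined and $J$ is positive definite.

\begin{lemma}\label{integr}
If $K$ is extremal, then $h>0$ holds $\mu$-almost everywhere, $\int h^{-1}dm<\infty$, and $-b\in N(K,o)$.
\end{lemma}

\begin{proof}
Let $\phi(s)=s^p/p$, or $\phi(s)=\log s$ if $p=0$. Since $\Phi_\mu(K,o)>0$, the function $\phi(h)$ is $\mu$-integrable. Fix $x\in\Int K$. For $0<t\leq1$, the functions
$$
\frac{\phi(h(u)-t\,x\cdot u)-\phi(h(u))}{t}
$$
are $\mu$-integrable and have non-positive integrals. As $t\downarrow0$, they increase to $-(x\cdot u)h^{p-1}$, which is $+\infty$ where $h=0$. By monotone convergence,
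$$
\int h_{K-x}\,h^{p-1}\,d\mu\leq\int h^p\,d\mu .
$$
As $h_{K-x}$ has a positive minimum, the first two claims follow. The inequality now says that $x\cdot b\geq0$ for all $x\in\Int K$, which is the third claim.
\end{proof}

We will use minimality only through the following inequality. Its advantage is that it does not involve the maximizing point of the competitor.

\begin{lemma}\label{key}
Let $K$ be extremal. Suppose that a pinched function $w$ and a finite measure $\nu\geq0$ on $\Sp$ satisfy
\begin{equation}\label{bal}
\int\frac{w\,u}{h}\,dm+\int u\,d\nu=o .
\end{equation}
Then, for all $Q\in\mathcal K(\Omega)$,
\begin{equation}\label{keyineq}
V(Q)^{\frac1n}\,\|w\|_{p',m}\leq\int\frac{w\,h_Q}{h}\,dm+\int h_Q\,d\nu .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{bal}, both sides are invariant under translations of $Q$. So we may assume that $o\in Q$ is a maximizing point for $Q$. Then $h_Q\geq0$, and
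$$
V(Q)^{\frac1n}\leq\frac{\Phi_\mu(Q)}{\Phi_\mu(K)}=\Big\|\frac{h_Q}h\Big\|_{p,m}.
$$
Now apply \eqref{holder}.
\end{proof}

Next we compare $K$ with a solution of the classical Minkowski problem. This device is familiar from the theory of curvature images (see, e.g., Ivaki \cite{IVA}). The measure $\nu$ accounts for a maximizing point on the boundary.

\begin{lemma}\label{EL}
Let $K$ be extremal. There is a measure $\nu$ on $\{u\in\Omega:h(u)=0\}$ such that
$$
S_K=n\big(h^{-1}m+\nu\big),\qquad\text{and hence}\qquad S_{K,p}=n\,\Phi_\mu(K)^{-p}\mu .
$$
If $\Omega=\Sp$, then $\nu=0$ when $b=o$, and $\nu=|b|\,\delta_{-b/|b|}$ otherwise.
\end{lemma}

\begin{proof}
Since $-b\in N(K,o)$, there is a finite measure $\nu$ on $\{u\in\Omega:h(u)=0\}$ with $\int u\,d\nu=-b$. For $\Omega=\Sp$ we take the one in the statement. By Minkowski's theorem, $n(h^{-1}m+\nu)=S_Q$ for a convex body $Q$, and $Q\in\mathcal K(\Omega)$.

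Lemma~\ref{key} with $w=1$ gives $V(Q)^{1/n}\leq V(Q)$, so $V(Q)\geq1$. On the other hand, $\frac1n\int h\,dS_Q=1=V(K)$. Thus $V(Q)=1$, and equality holds in \eqref{mink}. Hence $Q$ is a translate of $K$.
\end{proof}

As $S_{K,p}$ is homogeneous of degree $n-p$ in $K$, the dilates of $K$ realize all positive multiples of $\mu$.

\begin{lemma}\label{centroid}
Let $\Omega=\Sp$, let $\mu$ be absolutely continuous, and let $K$ be extremal. If $b\neq o$, then $o$ is the centroid of a facet of $K$.
\end{lemma}

\begin{proof}
Let $u_0=-b/|b|$. By Lemma~\ref{EL}, $F=F(K,u_0)$ is a facet. Let $x_F$ be its centroid.

Take any $n\times n$ matrix $A$, and for small $|\eps|$ put
$$
T=I+\eps A,\qquad Q=TK,\qquad z=-(T^T)^{-1}b,\qquad \eta=-J^{-1}(z+b)=O(\eps).
$$
Then $w(u)=1+\eta\cdot u$ and the measure $|z|\delta_{z/|z|}$ satisfy \eqref{bal}, and $h_Q(z)=h(-b)=0$. The left side of \eqref{keyineq} is
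$$
1+\frac\eps n\tr A+\int\eta\cdot u\,dm+O(\eps^2).
$$
We have $h_Q(u)=h(u+\eps A^Tu)$. The function $h$ is Lipschitz on $\R^n$, it has a gradient $Dh(u)$ for $m$-almost all $u$, and $1/h$ is $m$-integrable. By dominated convergence, the right side of \eqref{keyineq} is
$$
1+\eps\int\frac{u\cdot A\,Dh}{h}\,dm+\int\eta\cdot u\,dm+o(\eps).
$$
As $\eps$ may have either sign, $\tr A=n\int h^{-1}\,u\cdot A\,Dh\,dm$.

On the other hand, the divergence theorem for the field $Ax$ on $K$ and Lemma~\ref{EL} give
$$
\tr A=n\int\frac{u\cdot A\,Dh}{h}\,dm+|F|\,u_0\cdot Ax_F .
$$
So $u_0\cdot Ax_F=0$ for every $A$, which means that $x_F=o$.
\end{proof}

\section{Existence of extremal bodies}

Let $\mathcal M_\Lambda$ be the weakly compact set of probability measures on $\Sp$ with a density between $1/\Lambda$ and $\Lambda$. The two estimates below are known from \cite{CW} and \cite{BLYZ}, respectively. We include their short proofs.

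\begin{lemma}\label{coerc}
Let $K_j$ be convex bodies of volume $1$ whose diameters tend to infinity.
\begin{enumerate}
\item[(i)] If $-n<p<1$ and $\mu_j\in\mathcal M_\Lambda$, then $\Phi_{\mu_j}(K_j)\to\infty$.
\item[(ii)] If $p=0$ and $\mu$ satisfies the strict subspace concentration inequality, then $\Phi_\mu(K_j)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to find a subsequence with this property. Let the centroid of $K_j$ be $o$, and let $E_j\subset K_j\subset nE_j$, where $E_j$ is an origin-symmetric ellipsoid with semi-axes $a_{1j}\leq\dots\leq a_{nj}$. The product of the semi-axes lies between two positive constants, and $a_{nj}\to\infty$. We may assume that the directions of the axes tend to an orthonormal basis $e_1,\dots,e_n$. For fixed $\delta>0$ and large $j$,
\begin{equation}\label{axes}
h_{K_j}(u)\geq\delta a_{ij}/2\qquad\text{if }|u\cdot e_i|\geq\delta .
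\end{equation}

(i) Choose $q\in(0,n)$ with $-q\leq p$. By \eqref{axes}, H\"older's inequality and \eqref{BS},
$$
\int h_{K_j}^{-q}\,d\sigma\leq C(\delta a_{nj})^{-q}+C\,\sigma(\{|u\cdot e_n|<\delta\})^{1-q/n}.
$$
As $\delta$ is arbitrary, the integral tends to $0$. Hence $\Phi_{\mu_j}(K_j)\geq\|h_{K_j}\|_{-q,\mu_j}\to\infty$.

(ii) Let $\beta_k=\mu(\{u:|u\cdot e_i|<\delta\text{ for all }i>k\})$. For small $\delta$ we have $\beta_0=0$, $\beta_n=1$, and $\beta_k<k/n$ for $0<k<n$. By \eqref{axes},
\begin{align*}
\int\log h_{K_j}\,d\mu-\log\frac\delta2&\geq\sum_{i=1}^n(\beta_i-\beta_{i-1})\log a_{ij}\\
&=\frac1n\sum_{i=1}^n\log a_{ij}+\sum_{k=1}^{n-1}\Big(\frac kn-\beta_k\Big)\log\frac{a_{k+1,j}}{a_{kj}} .
\end{align*}
This tends to infinity because $a_{nj}/a_{1j}\to\infty$.
\end{proof}

By Lemmas~\ref{cont} and \ref{coerc} and the Blaschke selection theorem, an extremal body exists in both situations.

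\begin{proof}[Proof of Theorem~\ref{general}]
We may assume that $\mu(\Sp)=1$. Let $p=0$. Part (i) is Lemma~\ref{EL} with $\Omega=\Sp$.

For (ii), let $K$ be extremal with $\Omega=\supp\mu$. Then $V_K=\mu$ by Lemma~\ref{EL}. If $o\in\partial K$, then $h(v)=0$ for some $v\in\supp\mu$, and so $h(u)\leq C|u-v|$. This makes $\int h^{-1}d\mu$ infinite, contrary to Lemma~\ref{integr}.
\end{proof}

\section{The position of the origin in an extremal body}

From now on $n\geq3$, $\Omega=\Sp$, $2-n<p<1$, and
$$
a=\frac{n+p-2}2>0 .
$$
We start with an upper bound that holds for every solution. It comes from the standard volume estimate for sublevel sets in Monge-Amp\`ere theory.

\begin{lemma}\label{upper}
Let $o\in K$, and let $U\subset\Sp$ be a cap of angular radius at most $\pi/4$ on which $S_{K,p}$ has a density between $\alpha>0$ and $\beta$. Then, for all $t>0$,
$$
S_K(U\cap\{0<h_K\leq t\})\leq C(n,p)\,\beta\,\alpha^{-1/2}\,t^a .
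$$
\end{lemma}

\begin{proof}
We use \eqref{chart} with $e$ the center of $U$, so that $U$ corresponds to a ball $U'\subset\{|y|\leq1\}$. The image of $U\cap\{h_K\leq t\}$ lies in the convex set $D=\{y\in U':H(y)\leq2t\}$, and $dM_H\geq c\,\alpha\,t^{p-1}dy$ on $D$.

Suppose $|D|>0$. By John's theorem, $y_0+E\subset\overline D\subset y_0+nE$ for a point $y_0$ and an origin-symmetric ellipsoid $E\subset e^\perp$. Since $0\leq H\leq2t$ on $\overline D$, we have $\partial H(y_0+\frac12E)\subset4tE^\circ$, where $E^\circ$ is the polar of $E$ in $e^\perp$. Hence
$$
c\,\alpha\,t^{p-1}|E|\leq M_H(y_0+\tfrac12E)\leq Ct^{n-1}/|E| .
$$
It follows that $\sigma(U\cap\{h_K\leq t\})\leq|D|\leq C\alpha^{-1/2}t^{(n-p)/2}$. Therefore
$$
S_K(U\cap\{t/2<h_K\leq t\})\leq C\beta\,t^{p-1}\alpha^{-1/2}t^{(n-p)/2}=C\beta\,\alpha^{-1/2}t^a .
$$
We add these inequalities for $t,t/2,t/4,\dots$
\end{proof}

Minimality gives a bound in the opposite direction.

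\begin{lemma}\label{lower}
Let $K$ be extremal, with $b=o$ and $o\in\partial K$. Then $S_K(\{h\leq t\})\geq ct$ for some $c>0$ and all small $t>0$.
\end{lemma}

\begin{proof}
Let $e\in N(K,o)$ be a unit vector, and split $K$ into
$$
Q=\{x\in K:x\cdot e\leq-t\}\qquad\text{and}\qquad D=\{x\in K:x\cdot e\geq-t\}.
$$
For small $\eps>0$, the function $w(u)=1-\eps\,u\cdot J^{-1}e$ and the measure $\nu=\eps\delta_e$ satisfy \eqref{bal}. Put $\bar w=\int w\,dm=1+O(\eps)$. Then $\|w\|_{p',m}\geq\bar w-C_1\eps^2$ for a constant $C_1>0$. Since $h_Q\leq h$ and $h_Q(e)\leq-t$, Lemma~\ref{key} gives
$$
V(Q)^{\frac1n}\leq\frac{\bar w-\eps t}{\bar w-C_1\eps^2}.
$$
The choice $\eps=t/(2C_1)$ yields $V(D)=1-V(Q)\geq ct^2$.

For $x\in D$, let $x'=\frac12x+se$ with $s\geq0$ maximal such that $x'\in K$. Then $x'\in\partial K$, and $s\leq t/2$ because $x'\cdot e\leq0$. Each outer unit normal $u$ at $x'$ satisfies
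$$
h(u)=x'\cdot u\leq\tfrac12h(u)+\tfrac12t,
$$
that is, $h(u)\leq t$. So $\frac12D|_{e^\perp}$ is covered by the projection of the part of $\partial K$ with normals in $\{h\leq t\}$. Consequently,
$$
ct^2\leq V(D)\leq t\,\big|D|_{e^\perp}\big|\leq2^{n-1}t\,S_K(\{h\leq t\}).\qedhere
$$
\end{proof}

The two bounds are incompatible if $a>1$. For $a\leq1$ we need further competitors, and we now construct them.

Let $K$ be any convex body with $o\in\partial K$, and let $h=h_K$. There is a unit vector $e\in N(K,o)$ such that $-\delta e\in\Int K$ for some $\delta>0$. Indeed, otherwise some $v\neq o$ would satisfy $v\cdot x\leq0$ on $K$ and $v\cdot x\geq0$ on $-N(K,o)$. The first property gives $v\in N(K,o)$, and then the second fails at $x=-v$. We fix such an $e$, and define
$$
\tau(u)=\begin{cases}h(u)/(u\cdot e)&\text{if }u\cdot e>0,\\ \infty&\text{otherwise,}\end{cases}
\qquad\quad G(t)=\int_{\{\tau\leq t\}}u\cdot e\,dS_K(u).
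$$
Since $h(u)\geq c-\delta\,u\cdot e$ on $\Sp$, there is a $c_1>0$ such that $u\cdot e\geq c_1$ wherever $h$ is small. Hence, for small $t$,
\begin{equation}\label{GS}
c_1S_K(\{h\leq c_1t\})\leq G(t)\leq S_K(\{h\leq t\}).
\end{equation}
By a \emph{test function} we mean a Lipschitz function $\zeta$ with compact support in $(0,\infty)$, and we put $\zeta(0)=\zeta(\infty)=0$. The following estimate replaces the second variation formula for the volume, and requires no smoothness of $K$.

\begin{lemma}\label{volume}
Let $\zeta$ be a test function with $|\zeta'|\leq1$, and let
$$
K_\zeta=\{x\in\R^n:x\cdot u\leq h(u)+(u\cdot e)\,\zeta(\tau(u))\text{ for all }u\in\Sp\}.
$$
Then
$$
V(K_\zeta)\geq V(K)-\frac1n\int_0^\infty\big((1+\zeta')^n-1\big)\,G\,dt .
$$
\end{lemma}

\begin{proof}
The projection $P=K|_{e^\perp}$ has $o$ in its relative interior. Write
$$
K=\{x-ze:x\in P,\ g(x)\leq z\leq\bar g(x)\},
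$$
where $g\geq0$ is convex. Then $H(y)=h(e+y)=\max_{x\in P}(x\cdot y-g(x))$, and this is the value of $\tau$ in the direction of $e+y$. Let
$$
\Psi(t)=t+\zeta(t),\qquad g_1(x)=\sup_{y\in e^\perp}\big(x\cdot y-\Psi(H(y))\big).
$$
Let $x\in P$. The point $x-ze$ satisfies the constraints of $K_\zeta$ with $u\cdot e>0$ if $z\geq g_1(x)$, and those with $u\cdot e\leq0$ if $z\leq\bar g(x)$. Therefore
\begin{equation}\label{v1}
V(K_\zeta)\geq V(K)-\int_P(g_1-g)\,dx .
\end{equation}

Fix a unit vector $\theta\in e^\perp$, let $\rho=\max\{r:r\theta\in P\}$, and put
$$
\gamma(t)=\inf_{0<r\leq\rho}\frac{t+g(r\theta)}r\qquad(t\geq0).
$$
This function is concave and continuous, and its right derivative satisfies $\gamma'\geq1/\rho$. For $t>0$, let $R(t,\theta)=1/\gamma'(t)\in(0,\rho]$. By the definitions, $\theta\cdot y\leq\gamma(H(y))$ and $g(r\theta)\geq r\gamma(t)-t$. Hence, for $0<r\leq\rho$,
\begin{align*}
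g_1(r\theta)&\leq\sup_{t\geq0}\big(r\gamma(t)-\Psi(t)\big)\leq r\gamma(0)+\int_0^\infty(r\gamma'-\Psi')_+\,dt,\\
g(r\theta)&\geq\sup_{t\geq0}\big(r\gamma(t)-t\big)=r\gamma(0)+\int_0^\infty(r\gamma'-1)_+\,dt,
\end{align*}
where the equality holds because $\gamma'$ is non-increasing. We subtract, and use $s_+=s+(-s)_+$ and $\int_0^\infty\zeta'\,dt=0$, to obtain
$$
g_1(r\theta)-g(r\theta)\leq\int_{\supp\zeta}\Big[\Big(\Psi'-\frac rR\Big)_+-\Big(1-\frac rR\Big)_+\Big]\,dt .
$$
For $s\geq0$ we have
$$
\int_0^\rho\Big(s-\frac rR\Big)_+r^{n-2}\,dr\leq\frac{s^nR^{n-1}}{n(n-1)},
$$
with equality for $s=1$ since $R\leq\rho$. Integration in polar coordinates now gives
\begin{equation}\label{v2}
\int_P(g_1-g)\,dx\leq\frac1n\int_0^\infty\big((\Psi')^n-1\big)\,|P_t|\,dt,
\qquad P_t=\{r\theta:0\leq r\leq R(t,\theta)\}.
\end{equation}

It remains to show that $|P_t|=G(t)$ for almost all $t$. Let $x=r\theta\neq o$ be a relative interior point of $P$ at which $g$ is differentiable. The value of $\tau$ at the outer normal of $K$ at $x-g(x)e$ is $T(x)=x\cdot\nabla g(x)-g(x)$. Thus $G(t)=|\{T\leq t\}|$.

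By convexity, $T(x)+g(r'\theta)\geq r'\theta\cdot\nabla g(x)$ for $0<r'\leq\rho$, with equality at $r'=r$. So the infimum defining $\gamma(T(x))$ is attained at $r$, and $1/r$ is a supergradient of $\gamma$ at $T(x)$. It follows that $r\leq R(t,\theta)$ if $T(x)<t$, and $r\geq R(t,\theta)$ if $T(x)>t$. Hence
$$
|\{T<t\}|\leq|P_t|\leq|\{T\leq t\}|,
$$
and $|P_t|=G(t)$ wherever $G$ is continuous. The lemma follows from \eqref{v1} and \eqref{v2}.
\end{proof}

For test functions $\zeta$, we consider the quadratic form
\begin{align}
q(\zeta)&=(n-1)\int_0^\infty(\zeta')^2G\,dt-(1-p)\int_0^\infty\frac{\zeta^2}t\,dG(t)\notag\\
&=\int_0^\infty\Big[(n-1)(\zeta')^2+(1-p)\Big(\frac{2\zeta\zeta'}t-\frac{\zeta^2}{t^2}\Big)\Big]G\,dt .\label{form}
\end{align}

\begin{lemma}\label{stable}
Let $K$ be extremal, with $b=o$ and $o\in\partial K$. There is a $t_0>0$ such that $q(\zeta)\geq0$ for all test functions supported in $(0,t_0)$.
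\end{lemma}

\begin{proof}
For a test function $\zeta$, let $\varphi=\zeta(\tau)/\tau$ where $0<\tau<\infty$, and $\varphi=0$ elsewhere. This is a bounded function on $\Sp$. By Lemma~\ref{EL}, $dm=\frac1nh\,dS_K$. So the distribution of $\tau$ under $m$ is $\frac tn\,dG(t)$ on $(0,\infty)$, and
$$
\int\varphi\,dm=-\frac1n\int_0^\infty\zeta'G\,dt,\qquad\int\varphi^2\,dm=\frac1n\int_0^\infty\frac{\zeta^2}t\,dG(t).
$$

Suppose first that $\zeta$ satisfies the $n+1$ linear conditions
\begin{equation}\label{constr}
\int\varphi\,dm=0,\qquad\int\frac{\varphi\,u}h\,dm=o .
\end{equation}
For small $\eps>0$ we apply Lemma~\ref{key} with $Q=K_{\eps\zeta}$, $w=1-(1-p)\eps\varphi$ and $\nu=0$. By Lemma~\ref{volume}, by $p'-1=-1/(1-p)$, and by $h_Q\leq(1+\eps\varphi)h$, respectively,
\begin{align*}
V(Q)^{\frac1n}&\geq1-\frac{n-1}{2n}\,\eps^2\int_0^\infty(\zeta')^2G\,dt+O(\eps^3),\\
\|w\|_{p',m}&=1-\frac{1-p}2\,\eps^2\int\varphi^2\,dm+O(\eps^3),\\
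\int\frac{w\,h_Q}h\,dm&\leq1-(1-p)\,\eps^2\int\varphi^2\,dm .
\end{align*}
Comparing the terms of order $\eps^2$ in \eqref{keyineq}, we get $q(\zeta)\geq0$.

If the lemma were false, we could choose successively $n+2$ test functions with pairwise disjoint supports on each of which $q$ is negative. Then $q$ would be negative definite on their span. But this span contains a non-zero function satisfying \eqref{constr}, a contradiction.
\end{proof}

We can now locate the origin. Testing a stability inequality with powers is a well-known method for semilinear equations; see Crandall and Rabinowitz \cite{CR}, and Farina \cite{FAR} for solutions of finite Morse index.

\begin{theorem}\label{dich}
Let $n\geq3$, $p_n<p<1$ and $\mu\in\mathcal M_\Lambda$, and let $K$ be extremal. If $b=o$, then $o\in\Int K$. If $b\neq o$, then $o$ is the centroid of a facet of $K$.
\end{theorem}

\begin{proof}
The number $p_n$ is the smaller root of the convex quadratic polynomial
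$$
\Delta(p)=(n-1)(n+p-4)^2-8(1-p)(n+p-2).
$$
We have $\Delta(2-n)=4(n-1)$ and $\Delta(4-n)=-16(n-3)$, and for $n=3$ the roots are $-3/5$ and $1$. Hence $2-n<p_n<\min\{0,4-n\}$, and
\begin{equation}\label{neg}
\Delta(p)<0\qquad\text{if }p_n<p\leq4-n\text{ and }p<1 .
\end{equation}

The case $b\neq o$ is Lemma~\ref{centroid}. Suppose that $b=o$ and $o\in\partial K$. By Lemma~\ref{EL}, $S_K(\{h=0\})=0$, and $S_{K,p}$ has a pinched density. We apply Lemma~\ref{upper} to finitely many caps that cover $\Sp$. Together with Lemma~\ref{lower} and \eqref{GS}, this gives
\begin{equation}\label{two}
ct\leq G(t)\leq Ct^a\qquad\text{for small }t>0 .
\end{equation}
This is impossible if $a>1$. So let $a\leq1$, that is, $p\leq4-n$.

The value of $\Pi(k)=(n-1)k^2+(1-p)(2k-1)$ at $k=\frac{1-a}2$ is $\Delta(p)/16$. By \eqref{neg}, there is a $k>\frac{1-a}2\geq0$ with $\Pi(k)<0$. Take $t_0$ so small that Lemma~\ref{stable} and \eqref{two} apply on $(0,t_0)$. Fix a Lipschitz function $\chi$ with $\chi=1$ on $[0,t_0/3]$ and $\chi=0$ on $[2t_0/3,\infty)$. For $0<s<t_0/3$, let
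$$
\zeta_s(t)=\chi(t)\min\{(t/s)^k,1\}.
$$

Multiply $\zeta_s$ by the continuous function that is $0$ on $[0,\eps]$, $1$ on $[2\eps,\infty)$, and linear in between. The product is a test function. By the upper bound in \eqref{two}, this changes the integral \eqref{form} by $O(\eps^{a+2k-1})$, which tends to $0$ with $\eps$. So the integral \eqref{form} is non-negative for $\zeta_s$ as well. That is,
$$
0\leq\Pi(k)\int_0^s\frac{\zeta_s^2\,G}{t^2}\,dt-(1-p)\int_s^{t_0/3}\frac G{t^2}\,dt+C,
$$
where $C$ does not depend on $s$. The first term is non-positive. By the lower bound in \eqref{two}, the second tends to $-\infty$ as $s\to0$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{corC1}]
Let $\mu$ be the probability measure proportional to $f\sigma$. For $n\geq2$ and $-n<p<1$, an extremal body exists, and a dilate $K$ of it solves \eqref{eq} by Lemma~\ref{EL}.

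If $n\geq3$ and $p>p_n$, then Theorem~\ref{dich} applies. The centroid of a facet lies in its relative interior, and so has a unique outer unit normal. Theorem~\ref{main} therefore follows from parts (i) and (iii) of Theorem~\ref{reg}. In the remaining cases of the corollary, $n=2$ or $p\leq p_n<4-n$, and part (ii) applies.
\end{proof}

\section{A new necessary condition for cone-volume measures}\label{secnec}

We now show that, if the origin is interior, the total mass of $S_{K,p}$ is controlled by its density outside a cap. Nothing is assumed about the measure on the rest of the sphere. A different obstruction, for a measure concentrated on a great subsphere, was found by Saroglou \cite{SAR}.

\begin{lemma}\label{nec}
Let $n\geq3$, $0\leq p<1$ and $e\in\Sp$, and let $K$ be a convex body with $o\in K$ and $S_K(\{h_K=0\})=0$. Suppose that $W=\{u\in\Sp:u\cdot e\leq\frac12\}$ is covered by caps $U_1,\dots,U_N$ of angular radius at most $\pi/4$, and that on $U_i$ the measure $S_{K,p}$ has a density between $\alpha_i>0$ and $\beta_i$. Then
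\begin{equation}\label{necineq}
S_{K,p}(\Sp)\leq C(n,p)\Big(\sum_{i=1}^N\beta_i\,\alpha_i^{-\frac{1-p}{n-p}}\Big)^{\frac{n-p}{n-1}}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{upper}, $S_K(U_i)\leq C\beta_i(\alpha_i^{-1/2}t^a+t^{p-1})$ for all $t>0$. With $t=\alpha_i^{1/(n-p)}$, this becomes
$$
S_K(U_i)\leq C\beta_i\,\alpha_i^{-\frac{1-p}{n-p}}.
$$
From $\int u\cdot e\,dS_K=0$ we get $\frac12S_K(\Sp\setminus W)\leq S_K(W)$. So the surface area $S$ of $K$ is at most $3\sum_iS_K(U_i)$. Finally, H\"older's inequality and the isoperimetric inequality give
$$
S_{K,p}(\Sp)\leq(nV(K))^{1-p}S^p\leq CS^{\frac{n-p}{n-1}}.\qedhere
$$
\end{proof}

For instance, add to $\sigma$ any measure of sufficiently large mass on $\{u\cdot e\geq\frac34\}$. By \eqref{necineq}, the sum is not the cone-volume measure of a body with the origin in its interior.

\begin{proof}[Proof of Theorem~\ref{nonex}]
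Let $\lambda\geq2$, and suppose that a solution $K$ has $S_K(\{h_K=0\})=0$. Cover $W$ by $N\leq C\lambda^{n-1}$ caps of angular radius $1/\lambda$ with centers in $W$. On each of them we can choose the bounds so that $\beta_i\leq C\alpha_i$ and $\alpha_i\leq C\exp(\lambda/2)$. Then \eqref{necineq} yields
$$
\int f\,d\sigma\leq C\lambda^{n-p}\exp(\lambda/2).
$$
However, integration over $\{u\cdot e\geq\frac34\}$ shows that $\int f\,d\sigma\geq c\exp(3\lambda/4)$. The constants depend only on $n$ and $p$, so this is impossible for large $\lambda$.
\end{proof}

Finally, we describe how the extremal bodies pass from type (A) to type (B). The origin does not approach the boundary gradually, and the facet does not grow from a point.

\begin{theorem}\label{gap}
Let $n\geq3$ and $p_n<p<1$.
\begin{enumerate}
\item[(i)] There is a $c=c(n,p,\Lambda)>0$ such that every extremal body of a measure in $\mathcal M_\Lambda$ either contains $cB^n$, or has a facet of area at least $c$ with centroid $o$.
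\item[(ii)] If $p\geq0$, then for some $\lambda>0$ the probability measure $\mu_\lambda$ proportional to $\exp(\lambda\,u\cdot e)\,\sigma$ has extremal bodies of both types.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\mathcal X$ be the set of pairs $(\mu,K)$ with $\mu\in\mathcal M_\Lambda$ and $K$ extremal for $\mu$. Comparison with a ball bounds $\Phi_\mu(K)$ on $\mathcal X$. By Lemmas~\ref{cont} and \ref{coerc}, $\mathcal X$ is compact, and $\Phi_\mu(K)$ is positive and continuous on it. So the densities of the measures $S_{K,p}$ lie between two fixed positive constants, by Lemma~\ref{EL}.

Let $A(K)=S_K(\{h_K=0\})$. By Lemma~\ref{upper},
$$
0\leq\int(1-h_K/t)_+\,dS_K-A(K)\leq Ct^a
$$
on $\mathcal X$. Thus $A$ is a uniform limit of continuous functions on $\mathcal X$, and is continuous. The function $r(K)=\min_{\Sp}h_K$ is continuous as well. By Theorem~\ref{dich}, exactly one of $A(K)$ and $r(K)$ is positive, and if it is $A(K)$, then $A(K)$ is the area of the facet with centroid $o$. We take for $c$ the minimum of $A+r$ on $\mathcal X$.

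(ii) Let $I_A$ and $I_B$ be the sets of those $\lambda\in[0,\lambda_0]$ for which $\mu_\lambda$ has an extremal body of type (A) and (B), respectively. These sets cover $[0,\lambda_0]$, and they are closed by the proof of (i). By Theorem~\ref{nonex}, $\lambda_0\in I_B$.

If $K$ has volume $1$ and centroid $o$, then \eqref{BS} gives
$$
\Phi_{\mu_0}(K)\geq\|h_K\|_{p,\mu_0}\geq\|h_K\|_{-n,\mu_0}\geq\kappa_n^{-1/n},
$$
and the second inequality is strict unless $K$ is a ball. For the ball, $\|h_{K-\xi}\|_{p,\mu_0}\leq\|h_{K-\xi}\|_{1,\mu_0}=\kappa_n^{-1/n}$ for all $\xi\in K$. So the extremal bodies of $\mu_0$ are balls, and $0\in I_A\setminus I_B$. Since $[0,\lambda_0]$ is connected, $I_A$ and $I_B$ have a common point, and it is positive.
\end{proof}

\end{document}
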